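# Exact Keldysh Sigma Model for Single Trajectories of a Weakly Monitored Free-Fermion Gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** Keldysh sigma models of monitored fermions rely on saddle points, replicas and gradient expansions that have not been justified rigorously. We study a $d$-dimensional lattice Fermi gas under continuous density measurements of strength $\gamma$, in the limit $\gamma\to0$ with lengths and times of order $1/\gamma$. We prove that the generating functional of a single quantum trajectory becomes deterministic and is the unique solution of an explicit Hamilton–Jacobi equation. Its characteristics are saddle points of a time-local Keldysh nonlinear sigma model without replicas. The result holds far from equilibrium and to all orders in the source. It determines the counting statistics, entanglement spectrum and entropies of any region throughout the ballistic-to-diffusive crossover. As applications, we solve the purification of a thermal gas in closed form and prove the area-times-logarithm law for stationary entanglement, including its coefficient.

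## I. Introduction

Local measurements and static disorder both obstruct the spreading of charge and entanglement, and similar field theories have been proposed for the two. Yang, Zuo and Liu [1] mapped the Lindblad equation of a monitored Fermi gas to a time-local Keldysh nonlinear sigma model (KNSM). They obtained a Drude conductivity with scattering time $1/\gamma$. Their theory concerns the state averaged over measurement outcomes. It cannot give the entanglement of a trajectory, which is a nonlinear function of the state conditioned on those outcomes.

Two approaches address the conditional state. Cao, Tilloy and De Luca [2] proposed an ansatz of collapsing quasiparticle pairs, in which entanglement does not extend beyond the mean free path. Replica sigma models [3–7] instead predict a logarithmic regime, followed by localization corrections. These models have since been applied to time-dependent correlations [8]. Their explicit results come from Gaussian or long-wavelength expansions and require an analytic continuation in the number of replicas. For the averaged state, the counting statistics of a chain with a step initial condition is known exactly [9]. We know of no corresponding solution for the conditional state.

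In this work we give such a solution in the weak-measurement scaling limit, in every dimension. It has three features beyond the results above. It is proved from the stochastic master equation, without replicas. It contains all cumulants, including at the scale of the mean free path, where the statistics is not Gaussian. It also covers inhomogeneous initial states and the heating transient.

The proof adapts the velocity averaging method of kinetic theory [10]. The idea of characterizing a quenched free energy by a Hamilton–Jacobi equation is taken from Mourrat's work on inference [11]. The quadratic measurement term in our action has a counterpart in the hydrodynamics of monitored classical gases [12,13].

Section II defines the model and Sec. III states the main theorem. Section IV gives the sigma model and the Drude law. Sections V and VI treat purification and stationary entanglement. Appendices A–C contain the proofs.

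## II. Model

We consider spinless fermions on $(\mathbb Z/L\mathbb Z)^d$, with $N=L^d$ sites and

$$H=\sum_{i,j}h_{ij}c_i^\dagger c_j,\qquad h=\varepsilon(\hat k),\qquad v(k)=\nabla\varepsilon(k).$$

The hopping has finite range, and its hopping vectors generate $\mathbb Z^d$. Nearest-neighbor hopping is an example. The lattice regularizes the continuum model of Ref. [1].

Every occupation $n_j=c_j^\dagger c_j$ is monitored. The conditional state obeys the Itô equation

$$d\hat\rho=\mathcal L\hat\rho\,dt+\sqrt\gamma\sum_j\big(z\,n_j\hat\rho+\bar z\,\hat\rho\,n_j-2\,\mathrm{Re}\,z\,\langle n_j\rangle\hat\rho\big)dW_j, \tag{1}$$

$$\mathcal L\hat\rho=-i[H,\hat\rho]+\gamma\sum_j\big(n_j\hat\rho\,n_j-\tfrac12\{n_j,\hat\rho\}\big).$$

The $W_j$ are independent Brownian motions and $|z|=1$. We put $\eta=(\mathrm{Re}\,z)^2$. The choice $z=1$ is the continuous measurement of Ref. [2], while $z=i$ is a white-noise random potential. For every $z$, the averaged state obeys the Lindblad equation with generator $\mathcal L$.

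We take number-conserving Gaussian initial states, pure or mixed. Equation (1) preserves this class [2,7]. By Wick's theorem, the matrix $G_{ij}=\langle c_j^\dagger c_i\rangle$ obeys

$$dG=-i[h,G]dt-\gamma(G-\mathrm{diag}\,G)dt+\sqrt\gamma\sum_j\big[z(1-G)\Pi_jG+\text{h.c.}\big]dW_j, \tag{2}$$

where $\Pi_j=|j\rangle\langle j|$.

The *kinetic limit* is $\gamma\to0$ at fixed $\ell=\gamma L$ and $\tau=\gamma t$. The position $x=\gamma j$ lies on a torus $X$ of side $\ell$. The Brillouin zone carries the normalized measure $dk$, and an overbar on a function denotes its $k$ average. We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the inner product and norm of $L^2(dx\,dk)$.

## III. Keldysh partition function of a trajectory

We quantize a smooth phase-space function $b=\sum_{p,r}b_{p,r}e^{ip\cdot x}e^{ik\cdot r}$ by

$$\mathrm{Op}(b)=\tfrac12\sum_{p,r}b_{p,r}\{e^{i\gamma p\cdot\hat\jmath},e^{i\hat k\cdot r}\}.$$

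For real $b$, put $B=\mathrm{Op}(b)$ and $\hat B=\sum B_{ij}c_i^\dagger c_j$. The rescaled logarithm of the Keldysh partition function with source $b$ is

$$\Phi^\gamma_\tau(b)=\gamma^d\ln\mathrm{tr}\big(\hat\rho_{\tau/\gamma}e^{\hat B}\big)=\gamma^d\ln\det\big[1+(e^B-1)G_{\tau/\gamma}\big]. \tag{3}$$

No average over outcomes is taken, so $\Phi^\gamma$ is random.

We call a functional $\Phi$ on real $L^2$ *regular* if $\Phi(0)=0$ and, for each $b$, there is a function $0\le f\le1$ such that

$$0\le\Phi(b+c)-\Phi(b)-\langle f,c\rangle\le\tfrac14\|c\|^2\quad\text{for all }c. \tag{4}$$

Such a functional is convex, and its gradient $f=\Phi'(b)$ is $\frac12$-Lipschitz in $L^2$. Physically, $f$ is the Wigner function in the presence of the source.

The limiting equation is

$$\partial_\tau\Phi_\tau(b)=\langle f,v\cdot\nabla b\rangle+\mathcal U(b,f),\qquad f=\Phi_\tau'(b), \tag{5}$$

$$\mathcal U(b,f)=\int dx\,\Big[\overline{fe^{-b}}\;\overline{(1-f)e^{b}}-\bar f(1-\bar f)-2\eta(\bar f-\rho_\tau)^2\Big]. \tag{6}$$

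Here $\rho_\tau(x)$ is the $k$ average of the physical Wigner function $f^{(0)}_\tau=\Phi'_\tau(0)$. A *regular solution* is a family of regular functionals, continuous in $\tau$, that satisfies the time integral of Eq. (5) for all smooth $b$. We write $\tilde\Phi_\tau(b)=\Phi_\tau(b)-\langle f^{(0)}_\tau,b\rangle\ge0$.

**Theorem 1.** *Fix $\ell$ and $z$. Suppose the initial states satisfy $\Phi^\gamma_0(b)\to\Phi_0(b)$ for every smooth $b$. Then Eq. (5) has exactly one regular solution with initial value $\Phi_0$, and the following hold in the kinetic limit.*

*(a) For every smooth $b$, $\Phi^\gamma_\tau(b)\to\Phi_\tau(b)$ in probability, uniformly on bounded intervals of $\tau$.*

*(b) Let $A\subset X$ have a boundary of measure zero. Let $p_i$ be the eigenvalues of $G_A$, the restriction of $G_{\tau/\gamma}$ to the sites with $\gamma j\in A$. Then $\gamma^d\sum_i\delta_{p_i}$ converges weakly, in probability, to the measure $\nu$ of mass $|A|$ determined by*

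$$\int\ln[1+p(e^\lambda-1)]\,\nu(dp)=\Phi_\tau(\lambda1_A),\qquad\lambda\in\mathbb R. \tag{7}$$

*Hence all rescaled Rényi entropies of positive index converge. The von Neumann entropy satisfies*

$$\gamma^dS_A\to\int_{-\infty}^\infty\frac{\tilde\Phi_\tau(\lambda1_A)}{4\sinh^2(\lambda/2)}\,d\lambda. \tag{8}$$

*(c) The unconditional partition function $\gamma^d\ln\mathrm{tr}(e^{\hat B}e^{\tau\mathcal L/\gamma}\hat\rho_0)$ converges to the solution of Eq. (5) with $\eta=0$.*

The hypothesis covers the usual preparations. Thermal states, Fermi seas and domain walls with occupation $f_{\rm in}(x,k)$ have

$$\Phi_0(b)=\int dx\,dk\,\ln[1+f_{\rm in}(e^b-1)].$$

The Néel state of a chain has $\Phi_0(b)=\frac12\int dx\,dk\,\ln[(e^{b(x,k)}+e^{b(x,k+\pi)})/2]$, which encodes its entangled pairs.

## IV. Time-local Keldysh nonlinear sigma model

Let $\mathcal D=\partial_\tau+v\cdot\nabla$. We combine the source and the Wigner function into

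$$Q(x,k,\tau)=\begin{pmatrix}2f-1&2fe^{-b}\\2(1-f)e^{b}&1-2f\end{pmatrix},\qquad Q^2=1.$$

**Theorem 2.** *Let $\Phi$ be a regular solution and $b_T$ a bounded source. There is a bounded path $b_\tau$, $0\le\tau\le T$, ending at $b_T$, such that $(b_\tau,f_\tau)$ with $f_\tau=\Phi'_\tau(b_\tau)$ is a weak solution of*

$$\mathcal DQ=\big[\tfrac12\bar Q-2\eta(\bar f-\rho_\tau)\sigma_z,\;Q\big]. \tag{9}$$

*Along this path,*

$$\Phi_T(b_T)=\Phi_0(b_0)+\int_0^T\!d\tau\!\int\!dx\,\Big[\overline{f\,\mathcal Db}+\tfrac18\mathrm{tr}(\bar Q^2-1)-\tfrac\eta8\big(\mathrm{tr}\,\sigma_z\bar Q-4\rho_\tau+2\big)^2\Big]. \tag{10}$$

Equation (10) is a time-local KNSM action before any gradient expansion, and Eq. (9) is its saddle-point equation.

For $\eta=0$, Eq. (9) has the form of the Eilenberger equation [14] of a disordered metal with isotropic scattering. Together with Theorem 1(c), this makes the analogy of Ref. [1] between measurements and disorder precise. Conditioning on the outcomes adds only the last term of Eq. (10). That term pins the density of the saddle point to the physical density.

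Without a source, the theory reduces to

$$\mathcal Df^{(0)}=\rho_\tau-f^{(0)}. \tag{11}$$

This Boltzmann equation is known for the averaged state [2]. By Theorem 1 it holds along a typical individual trajectory.

The total current decays as $e^{-\gamma t}$, which is the Drude law. The corresponding diffusion tensor is $V/\gamma$, where $V=\overline{vv^{\mathsf T}}$ is positive definite. The average runs over the whole Brillouin zone, in place of the Fermi surface used in Ref. [1], because measurements heat the gas [3].

## V. Purification

Suppose that $\Phi_0$ is invariant under translations in $x$, as it is for a thermal state. By uniqueness, so is $\Phi_\tau$, and the density $\rho$ is constant.

For a constant source $\lambda$, the transport term in Eq. (5) vanishes and the first two terms in Eq. (6) cancel. Thus $\psi(\tau,\lambda)=\ell^{-d}\tilde\Phi_\tau(\lambda)$ is a $C^1$, globally Lipschitz solution of

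$$\partial_\tau\psi+2\eta(\partial_\lambda\psi)^2=0 .$$

Such a solution is given by the Hopf–Lax formula [15]. Equation (8) with $A=X$ then gives the following result.

**Corollary.** *For $\eta>0$, the entropy per site of the conditional state converges in probability to*

$$s(\tau)=\int_{-\infty}^\infty\frac{d\lambda}{4\sinh^2(\lambda/2)}\,\min_\mu\Big[\psi(0,\mu)+\frac{(\lambda-\mu)^2}{8\eta\tau}\Big]. \tag{12}$$

For an initial occupation $f_{\rm in}(k)$, one has $\psi(0,\mu)=\int dk\,\{\ln[1+f_{\rm in}(e^\mu-1)]-\mu f_{\rm in}\}$. Dimension and band structure enter only through the initial spectrum of $G$.

If the initial entropy density is positive, then $\psi(0,\mu)>0$ for $\mu\ne0$. In that case $\tau\psi$ increases to $\lambda^2/(8\eta)$, and monotone convergence gives

$$\lim_{\tau\to\infty}\tau\,s(\tau)=\frac{\pi^2}{12\eta}. \tag{13}$$

Algebraic purification is known from random-matrix models [16,17] and from the Gaussian sigma model [8]. Equation (12) gives the entire curve for the local Hamiltonian, including the non-Gaussian stage $\gamma t\sim1$.

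## VI. Stationary entanglement

Let $A=\ell\Omega$, where $\Omega$ is a fixed subset of the unit torus. We assume that $\Omega$ has a $C^1$ boundary or is a finite union of boxes. With $\chi=\rho(1-\rho)$ and the unit normal $\mathbf n$, define

$$\kappa=\frac1\pi\int_{\partial\Omega}\sqrt{\frac{\chi\,\mathbf n\cdot V\mathbf n}{2\eta}}\;dS. \tag{14}$$

For a function $Y$ of the conditional state, we write $Y\simeq y$ if

$$\lim_{\ell\to\infty}\ \limsup_{\gamma\to0}\ \limsup_{t\to\infty}\ \mathbb E\Big|\frac{\gamma^dY}{\ell^{d-1}\ln\ell}-y\Big|=0 .$$

The long-time limit is taken first, at finite $\gamma$ and $L$.

**Theorem 3.** *Let $\eta>0$, and take any Gaussian initial states whose mean filling tends to $\rho\in(0,1)$. For every continuous function $\vartheta$ on $[0,1]$,*

$$S_A\simeq\frac{\pi^2}3\kappa,\qquad \mathrm{tr}\big[G_A(1-G_A)\vartheta(G_A)\big]\simeq\kappa\int_0^1\vartheta(p)\,dp. \tag{15}$$

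The entanglement spectrum therefore has density proportional to $1/[p(1-p)]$. The charge variance is $\simeq\kappa$, and the Rényi entropy of index $n>1$ is $\simeq\frac{\pi^2}6(1+\frac1n)\kappa$.

For an interval of a chain with $\varepsilon=-2J\cos k$ and $J>0$, the leading behavior is

$$S_A\sim\frac{2\pi J}{3\gamma}\sqrt{\frac{\rho(1-\rho)}{\eta}}\;\ln(\gamma L).$$

The logarithmic law and the ratio $\pi^2/3$ were predicted by the replica theories [3–7], and Theorem 3 proves them in this order of limits. The collapsed-pair ansatz [2] keeps $\gamma S_A$ bounded as $\ell\to\infty$. It is therefore not exact even as $\gamma\to0$.

## VII. Discussion and conclusion

We have shown that a time-local KNSM is exact for weakly monitored lattice fermions in the kinetic limit. One action describes the averaged state, a fixed realization of noise, and a fixed measurement record.

The theorems take $\gamma\to0$ at fixed $\gamma L$, and we give no rate of convergence. They do not address $L\to\infty$ at fixed $\gamma$. In particular, they are compatible with the area law predicted in one dimension at exponentially large lengths [3,7]. Projective measurements and interactions are not covered. Controlling the corrections to Eq. (9) would be the next step toward the localization regime.

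## Appendix A: From the stochastic master equation to the Hamilton–Jacobi equation

In this appendix, constants may depend on $\ell$, the time horizon $T$ and the smooth symbols. They do not depend on the state. The Hilbert–Schmidt norm is $\|\cdot\|_{\rm HS}$.

### 1. Symbols and tilted states

The two unitaries in the definition of Op commute up to a phase $e^{\pm i\gamma p\cdot r}$. Summing over Fourier modes gives

$$\begin{aligned}\mathrm{Op}(a)\mathrm{Op}(a')&=\mathrm{Op}(aa')+O(\gamma),\\ i[h,\mathrm{Op}(a)]&=\gamma\,\mathrm{Op}(v\cdot\nabla a)+O(\gamma^2),\\ \gamma^d\,\mathrm{tr}\,\mathrm{Op}(a)&=\textstyle\int a+O(\gamma).\end{aligned} \tag{A1}$$

The first two relations hold in operator norm. Differentiating $e^{-s\mathrm{Op}(a)}\mathrm{Op}(e^{sa})$ in $s$ gives $e^{\mathrm{Op}(a)}=\mathrm{Op}(e^a)+O(\gamma)$. For real $a$ and continuous $\vartheta$, convergence of moments gives $\gamma^d\mathrm{tr}\,\vartheta(\mathrm{Op}(a))\to\int\vartheta(a)$.

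Put $E=e^B$ and $K(G,E)=G[1+(E-1)G]^{-1}$. The tilted state $\hat\rho^b\propto e^{\hat B/2}\hat\rho\,e^{\hat B/2}$ is Gaussian, with correlation matrix $G^b=E^{1/2}KE^{1/2}$. Hence $0\le K\le E^{-1}$, and $[1+(E-1)G]^{-1}=1-(E-1)K$ is bounded. We also have

$$\begin{aligned}d_E\ln\det[1+(E-1)G]&=\mathrm{tr}(K\,dE),\\ K(G,E)-K(G,E')&=K(G,E)(E'-E)K(G,E'),\\ K(G,E)-K(G',E)&=[1+G'(E-1)]^{-1}(G-G')[1+(E-1)G]^{-1}.\end{aligned} \tag{A2}$$

In particular, $K$ is Lipschitz in both arguments in Hilbert–Schmidt norm.

Define $w(b;c)=\gamma^d\mathrm{tr}(G^b\,\mathrm{Op}(c))$. For real $c$, put $C=\mathrm{Op}(c)$. Since $e^{B+C}=E^{1/2}e^CE^{1/2}+O(\gamma)$, the first line of Eq. (A2) gives

$$\Phi^\gamma(b+c)-\Phi^\gamma(b)=\gamma^d\ln\mathrm{tr}(\hat\rho^be^{\hat C})+O(\gamma).$$

The second derivative of $\ln\mathrm{tr}(\hat\rho^be^{s\hat C})$ in $s$ equals $\mathrm{tr}[G'C(1-G')C]$ for some $0\le G'\le1$. It therefore lies in $[0,\frac12\mathrm{tr}\,C^2]$. Using also $0\le G^b\le1$, we obtain

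$$\begin{gathered}-o(1)\le\Phi^\gamma(b+c)-\Phi^\gamma(b)-w(b;c)\le\tfrac14\|c\|^2+o(1),\\ -\textstyle\int c_--o(1)\le w(b;c)\le\int c_++o(1),\end{gathered} \tag{A3}$$

where $c_\pm$ are the positive and negative parts of $c$. These bounds imply $|\Phi^\gamma(b)-\Phi^\gamma(b')|\le\|b-b'\|_{L^1}+o(1)$.

### 2. Itô formula

Let $Z=\mathrm{tr}(e^{\hat B}\hat\rho)$ and define

$$\alpha_j=K_{jj},\qquad\beta_j=(E-EKE)_{jj},\qquad F_j=(KE)_{jj}.$$

The operator $e^{\hat B/2}n_je^{-\hat B/2}$ is the second quantization of $E^{1/2}\Pi_jE^{-1/2}$. Wick's theorem in the state $\hat\rho^b$ therefore gives

$$\mathrm{tr}(e^{\hat B}n_j\hat\rho)/Z=F_j,\qquad\mathrm{tr}(e^{\hat B}n_j\hat\rho\,n_j)/Z=|F_j|^2+\alpha_j\beta_j.$$

The Hamiltonian contributes $\mathrm{tr}(K\,i[h,E])\,dt$ to $d\ln Z$. By Duhamel's formula and Eq. (A1),

$$i[h,E]=\gamma E^{1/2}\mathrm{Op}(v\cdot\nabla b)E^{1/2}+O(\gamma^2).$$

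Itô's formula applied to Eq. (1) now yields

$$\begin{aligned}d\Phi^\gamma_\tau(b)={}&\Big\{w(b;v\cdot\nabla b)+\gamma^d\sum_j\Big[\alpha_j\beta_j+|F_j|^2-\mathrm{Re}F_j-2\big(\mathrm{Re}\,[z(F_j-G_{jj})]\big)^2\Big]+O(\gamma)\Big\}d\tau\\&+\gamma^d\sum_jm_j\,dW_j(t),\end{aligned} \tag{A4}$$

with $m_j=2\sqrt\gamma\,\mathrm{Re}[z(F_j-G_{jj})]$. The drift is bounded. The martingale has quadratic variation $O(\gamma^d)$ on $[0,T]$.

### 3. Velocity averaging

Equation (A4) contains products of microscopic diagonal entries. The following lemma shows that these entries vary only on the scale $1/\gamma$. For a matrix $M$, put $M_q=N^{-1/2}\sum_je^{-iq\cdot j}M_{jj}$, and let $|q|$ be the distance from $q$ to $2\pi\mathbb Z^d$.

**Lemma 1.** *Let $M(t)$ be any of $G$, $K$, $KE$ and $E-EKE$. Then*

$$\lim_{\Lambda\to\infty}\limsup_{\gamma\to0}\ \mathbb E\int_0^Td\tau\;\gamma^d\!\!\sum_{|q|>\gamma\Lambda}|M_q(\tau/\gamma)|^2=0 .$$

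*Proof.* We first treat the free evolution $M^{\rm f}(s)=e^{-ihs}Me^{ihs}$ of an arbitrary matrix. In the momentum basis,

$$M^{\rm f}_q(s)=N^{-1/2}\sum_kM_{k+q,k}\,e^{-is\Delta_q(k)},\qquad\Delta_q(k)=\varepsilon(k+q)-\varepsilon(k).$$

Expand the square, average over $0\le s\le\delta/\gamma$, and use $2|ab|\le|a|^2+|b|^2$. This gives

$$\frac\gamma\delta\int_0^{\delta/\gamma}|M^{\rm f}_q|^2ds\le\Big(\sum_k|M_{k+q,k}|^2\Big)\sup_{u\in\mathbb R}\frac1N\sum_k\min\Big(1,\frac{2\gamma}{\delta|\Delta_q(k)-u|}\Big). \tag{A5}$$

The hopping vectors generate $\mathbb Z^d$, so $\|\Delta_q\|_{L^2(dk)}\ge c_0|q|$ for some $c_0>0$. The normalized functions $\Delta_q/\|\Delta_q\|$ belong to the compact set $\mathcal P$ of real trigonometric polynomials with zero mean, unit norm and degree at most that of $\varepsilon$. Define

$$\Theta(y)=\sup_{P\in\mathcal P,\ u\in\mathbb R}\int dk\,\min\Big(1,\frac2{y|P(k)-u|}\Big).$$

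Every level set of every $P\in\mathcal P$ has measure zero. Dini's theorem for bounded $u$, and a direct bound for large $u$, give $\Theta(y)\to0$ as $y\to\infty$. At fixed $y$ the integrands are uniformly Lipschitz, so their Riemann sums converge uniformly. The sum of Eq. (A5) over $|q|>\gamma\Lambda$ is therefore at most

$$[\Theta(c_0\delta\Lambda)+o(1)]\,\|M\|_{\rm HS}^2.$$

We now compare the actual and free evolutions. In the interaction picture, the drift in Eq. (2) has Hilbert–Schmidt norm at most $\gamma\sqrt N$. The quadratic variation is at most $4\gamma N$ per unit time. In addition, $e^{-ihs}Ee^{ihs}-E=O(\gamma s)$. By Eq. (A2),

$$\mathbb E\|M(t+s)-e^{-ihs}M(t)e^{ihs}\|^2_{\rm HS}\le CN\delta\qquad\text{for }\gamma s\le\delta\le1.$$

Cover $[0,T/\gamma]$ by windows of length $\delta/\gamma$. In each window, replace $M$ by the free evolution of its initial value. Since $\sum_q|M_q|^2\le\|M\|_{\rm HS}^2$, the upper limit in the lemma is at most $C[\delta+\Theta(c_0\delta\Lambda)]$. Take $\delta=\Lambda^{-1/2}$. ∎

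### 4. Passage to the limit

**Proposition 1.** *Take arbitrary Gaussian initial states, possibly random but independent of the subsequent noise. Every sequence $\gamma\to0$ has a subsequence along which $\Phi^\gamma$ converges in law. The limit is almost surely a regular solution of Eq. (5).*

*Proof.* Let $\mathcal B$ be the countable space of real trigonometric polynomials with rational coefficients. By Eq. (A4), each $\Phi^\gamma_\cdot(b)$ is tight in $C[0,T]$. A diagonal argument gives joint convergence in law for all $b\in\mathcal B$.

By Eq. (A3), for each integer $m\ge1$, $w(b;c)$ is within $\|c\|^2/(4m)+o(1)$ of

$$m\,[\Phi^\gamma(b+c/m)-\Phi^\gamma(b)].$$

Hence $w$ converges jointly with $\Phi^\gamma$, uniformly in $\tau$. Its limit has the form $\langle f,c\rangle$ with $0\le f\le1$. The limit $\Phi$ satisfies Eq. (4) on $\mathcal B$, and extends by continuity to a regular functional. The $L^1$ bound in Eq. (A3) extends the convergence of $w(b;c)$ to every smooth $c$.

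For a fixed Fourier mode $p$ of $X$, Eq. (A1) gives

$$\gamma^d\sum_je^{-i\gamma p\cdot j}\alpha_j=w(b;e^{-ip\cdot x}e^{-b})+O(\gamma).$$

Thus the fixed modes of $\alpha_j$ converge to those of $\overline{fe^{-b}}$. In the same way, the modes of $\beta_j$, $F_j$ and $G_{jj}$ converge to those of $\overline{(1-f)e^b}$, $\bar f$ and $\rho_\tau$. The limit $\bar f$ is real.

Write the quadratic sums in Eq. (A4) using Parseval's identity. Lemma 1 allows us to truncate them to $|p|\le\Lambda$, take $\gamma\to0$, and then take $\Lambda\to\infty$. The result is the integrated form of Eq. (5) for $b\in\mathcal B$. Approximation in $C^1$ extends it to all smooth $b$. ∎

## Appendix B: Characteristics and proofs of Theorems 1 and 2

### 1. The Boltzmann equation

Insert the source $sb$ in Eq. (5). Since $\Phi'(sb)=f^{(0)}+O(s)$ in $L^2$, the $\eta$ term is $O(s^2)$ and

$$\mathcal U(sb,\Phi'(sb))=s\langle\rho_\tau-f^{(0)},b\rangle+O(s^2).$$

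The terms of order $s$ give Eq. (11) in weak form. Its bounded solution is unique by Duhamel's formula and Gronwall's inequality. Thus $\Phi_0$ determines $\rho_\tau$.

### 2. Chain rule

Call $b_\tau$ an *admissible path* if it has the form

$$b_\tau(x,k)=b_0(x-\tau v,k)+\int_0^\tau r_s(x-(\tau-s)v,k)\,ds$$

with $b_0$ and $r=\mathcal Db$ bounded and measurable.

**Lemma 2.** *For a regular solution and an admissible path, with $f_\tau=\Phi_\tau'(b_\tau)$,*

$$\Phi_T(b_T)-\Phi_0(b_0)=\int_0^T\big[\langle f,\mathcal Db\rangle+\mathcal U(b,f)\big]d\tau. \tag{B1}$$

*Proof.* Suppose first that the path is smooth. On a partition of $[0,T]$, split each increment into a change of time at fixed source and a change of source at fixed time. Apply Eq. (5) to the first and Eq. (4) to the second.

The gradient $\Phi'_\tau(b)$ is Lipschitz in $b$. It is weakly continuous in $\tau$, because Eq. (4) makes $\langle\Phi'_\tau(b),c\rangle$ a uniform limit of continuous difference quotients. The sums therefore converge to Eq. (B1).

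For a general path, approximate $b_0$ and $r$ in $L^2$ by uniformly bounded smooth functions. On bounded functions, $\mathcal U$ is Lipschitz in $L^2\times L^2$, so both sides converge. ∎

### 3. Comparison

Write $\alpha=\overline{fe^{-b}}$ and $\beta=\overline{(1-f)e^b}$. The functional derivatives of $\mathcal U$ are

$$\begin{aligned}\mathcal U_f&=\beta e^{-b}-\alpha e^b-1+2\bar f-4\eta(\bar f-\rho_\tau),\\ \mathcal U_b&=\alpha(1-f)e^b-\beta fe^{-b}.\end{aligned} \tag{B2}$$

**Lemma 3.** *Let $\Phi$ be a regular solution. Let $f^*_\tau(b)$ take values in $[0,1]$, be measurable in $\tau$, and be uniformly Lipschitz in $b\in L^2$. For every bounded $b_T$ there is an admissible path ending at $b_T$, with $\|b_\tau\|_\infty\le\|b_T\|_\infty+4(T-\tau)$, such that*

$$\Phi_T(b_T)-\Phi_0(b_0)=\int_0^T\big[\langle f^*,\mathcal Db\rangle+\mathcal U(b,f^*)\big]d\tau,\qquad f^*=f^*_\tau(b_\tau). \tag{B3}$$

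*Proof.* We solve, backward in time,

$$\mathcal Db=-\mathcal U_f\big(b,\tfrac12[\Phi'_\tau(b)+f^*_\tau(b)]\big). \tag{B4}$$

Put $R_\tau=\|b_T\|_\infty+4(T-\tau)$, and first truncate $b$ to $[-R_\tau,R_\tau]$ inside the exponentials in Eq. (B2). The right side of Eq. (B4) is then bounded and globally Lipschitz in $L^2$. Picard iteration gives a solution.

At a point where $b\ge R_\tau$, the truncated quantities obey $\beta e^{-b}\le1-\bar f$ and $\alpha e^b\ge\bar f$. Hence $\mathcal U_f\le4$ there. Similarly, $\mathcal U_f\ge-4$ wherever $b\le-R_\tau$. Integrating backward along almost every free trajectory gives $|b_\tau|\le R_\tau$. The truncation is therefore inactive.

Since $\mathcal U$ is quadratic in $f$, Eq. (B4) implies

$$\mathcal U(b,f)-\mathcal U(b,f^*)=\big\langle\mathcal U_f(b,\tfrac12[f+f^*]),f-f^*\big\rangle=-\langle\mathcal Db,f-f^*\rangle.$$

Substitution in Eq. (B1) gives Eq. (B3). ∎

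### 4. Proof of Theorem 1

*Uniqueness and (a).* Let $\Phi$ and $\Psi$ be regular solutions with the same initial value. They have the same $\rho_\tau$. Apply Lemma 3 with $f^*=\Psi'$, and apply Lemma 2 to $\Psi$ along the resulting path. Then

$$\Phi_T(b_T)-\Psi_T(b_T)=\Phi_0(b_0)-\Psi_0(b_0)=0.$$

Proposition 1 gives existence and shows that every subsequential limit is this deterministic solution. This proves (a).

*Part (b).* Sources that depend only on $x$ are diagonal matrices. For such sources,

$$|\Phi^\gamma(b)-\Phi^\gamma(b')|\le\gamma^d\sum_j|b-b'|(\gamma j).$$

Smooth approximation therefore extends (a) to $b=\lambda1_A$. The rescaled spectral measures live on $[0,1]$, and their masses tend to $|A|$. Every limit point satisfies Eq. (7), which fixes its moments. The entropies are integrals of continuous functions against these measures, so they converge.

Equation (8) follows from a form of the Klich–Levitov relation [18]:

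$$-p\ln p-(1-p)\ln(1-p)=\int_{-\infty}^\infty\frac{\ln[1+p(e^\lambda-1)]-\lambda p}{4\sinh^2(\lambda/2)}\,d\lambda.$$

To check this identity, note that both sides vanish at $p=0$. After symmetrizing in $\lambda$, the $p$ derivative of the right side is

$$(1-2p)\int_1^\infty\frac{du}{(1-p+pu)(p+(1-p)u)}=\ln\frac{1-p}p.$$

*Part (c).* The averaged state does not depend on $z$, so we take $z=i$. The Boué–Dupuis formula [19] states that, for a bounded measurable functional $Y$ of Brownian motion,

$$\ln\mathbb Ee^{Y(W)}=\sup_u\mathbb E\Big[Y\Big(W+\int_0^\cdot u\,dt\Big)-\frac12\int|u|^2dt\Big].$$

The supremum is over adapted, square-integrable controls. Apply this to $Y=\gamma^{-d}\Phi^\gamma_\tau(b)$. The control $u=0$ and part (a) give the lower bound.

Since $\Phi^\gamma$ is bounded, nearly optimal controls satisfy $\gamma^d\,\mathbb E\int|u|^2dt\le C$. We show that such controls do not change the limit.

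The control adds the drift $i\sqrt\gamma\,[\mathrm{diag}\,u,G]$ to Eq. (2). Over one window in Lemma 1, this drift contributes a squared Hilbert–Schmidt displacement of at most $4\delta\int_{\rm window}|u|^2dt$. Summing over windows adds $O(\delta^2)$ to the bound in that lemma, so the lemma still holds.

The control also adds $\gamma^d\int\sum_jm_ju_j\,dt$ to $\Phi^\gamma$, where now $m_j=-2\sqrt\gamma\,\mathrm{Im}F_j$. Its expected modulus is at most

$$C\Big[\mathbb E\int d\tau\,\gamma^d\sum_j(\mathrm{Im}F_j)^2\Big]^{1/2}.$$

The fixed Fourier modes of $\mathrm{Im}F_j$ are $O(\gamma)$, and Lemma 1 controls the remaining modes. This term therefore tends to zero.

Proposition 1 and uniqueness thus give the same limit $\Phi_\tau(b)$ for the controlled process. The control cost is nonnegative, which proves the upper bound. ∎

### 5. Proof of Theorem 2

Take $f^*=\Phi'$ in Lemma 3, so that $\mathcal Db=-\mathcal U_f(b,f)$. For a smooth path $c_\tau$, subtract Eq. (B1) for $b$ from Eq. (B1) for $b+sc$. The change of $f$ is $O(s)$ in $L^2$, and at first order it multiplies $\mathcal Db+\mathcal U_f=0$. The terms of order $s$ give

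$$\langle f_T,c_T\rangle-\langle f_0,c_0\rangle=\int_0^T\big[\langle f,\mathcal Dc\rangle+\langle\mathcal U_b,c\rangle\big]d\tau .$$

This is the weak form of $\mathcal Df=\mathcal U_b$. By Eq. (B2), the two equations for $f$ and $b$ are equivalent to the entries of Eq. (9). Equation (10) is Eq. (B1), because

$$\mathrm{tr}(\bar Q^2-1)=8[\alpha\beta-\bar f(1-\bar f)],\qquad\mathrm{tr}\,\sigma_z\bar Q=4\bar f-2.\qquad ∎$$

## Appendix C: Proof of Theorem 3

In this appendix, $C$ may depend on $\varepsilon$, $\rho$, $\eta$ and $\Omega$. It does not depend on $\ell$, $T$, $\lambda$ or the solution.

### 1. Reduction to the limiting equation

At fixed $\gamma$ and large $L$, the averaged state $\varrho=\mathbb E\hat\rho$ satisfies

$$\partial_t\mathrm{tr}\,\varrho^2=-\gamma\sum_j\|[n_j,\varrho]\|_{\rm HS}^2.$$

Every limiting trajectory therefore stays diagonal in the occupation basis. It is then constant and commutes with $H$. Hopping connects all configurations of equal particle number, so $\varrho$ tends to the uniform mixture in each number sector, with the initial sector weights.

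The filling has variance at most $1/(4N)$ in a Gaussian state. Within a uniform sector of $n$ particles, $\gamma^d\hat B$ has mean $(n/N)\gamma^d\mathrm{tr}B$ and variance $O(\gamma^d)$. Now $w(0;b)$ is the expectation of $\gamma^d\hat B$ in the conditional state. By Jensen's inequality, $w(0;b)\to\rho\int b$ in mean square when $t\to\infty$ and then $\gamma\to0$.

Restart Eq. (1) at time $t-T/\gamma$. By Proposition 1 and Eq. (11), each subsequential limit is almost surely a regular solution with $f^{(0)}\equiv\rho$. The argument for Theorem 1(b) applies to this limit. It remains to prove the following deterministic statement.

**Proposition 2.** *There is a choice $T=T(\ell)$ such that, uniformly over regular solutions with $f^{(0)}\equiv\rho$,*

$$\frac{\tilde\Phi_T(\lambda1_A)}{\ell^{d-1}\ln\ell}\to\frac{\kappa\lambda^2}2\qquad(\ell\to\infty)$$

*for each real $\lambda$. For all $\ell\ge2$ and all $\lambda$, this ratio lies in $[0,C\lambda^2(1+|\lambda|)]$.*

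Given Proposition 2, dominated convergence in Eq. (8) proves the first part of Eq. (15).

For the second part, let $\mu_\ell=p(1-p)\nu/(\ell^{d-1}\ln\ell)$. The ratio in Proposition 2 is the integral against $\mu_\ell$ of

$$\frac{\ln[1+p(e^\lambda-1)]-\lambda p}{p(1-p)}.$$

For $\lambda\ne0$ this function is continuous and strictly positive on $[0,1]$, so the masses of $\mu_\ell$ are bounded. Differentiating in $\lambda$ shows that every limit point $\mu$ satisfies

$$\int\frac{e^\lambda-1}{1+p(e^\lambda-1)}\,\mu(dp)=\kappa\lambda.$$

This fixes the moments of $\mu$, and its solution is $\mu=\kappa\,dp$.

### 2. Test function

We use the harmonic extension that appears as the saddle point of the replica theories [4,6]. Let $\omega(q)=\sqrt{8\eta\chi\,q\cdot Vq}$, and let $P_\sigma$ be the Poisson kernel with Fourier transform $e^{-\sigma\omega(q)}$. Define

$$\xi_\tau=\lambda P_\sigma*1_A,\qquad\sigma=r+T-\tau,\qquad r=r_0(1+|\lambda|),$$

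where $r_0\ge1$ is a sufficiently large constant. Then

$$\partial_\tau^2\xi+8\eta\chi\,\nabla\cdot V\nabla\xi=0. \tag{C1}$$

Let $\partial^m$ denote any space or time derivative of order $m=1,2$. The kernel $\partial^mP_\sigma$ has zero integral and is bounded by $C\sigma^{-m}P_\sigma$. Also,

$$\|1_A(\cdot-y)-1_A\|^2\le C\ell^{d-1}|y|,\qquad\int P_\sigma(y)|y|^{1/2}dy\le C\sigma^{1/2}.$$

With $a=\ell^{(d-1)/2}$, Minkowski's inequality gives

$$\|\partial^m\xi\|_\infty\le C|\lambda|\sigma^{-m},\qquad\|\partial^m\xi\|\le C|\lambda|a\,\sigma^{1/2-m},\qquad\|\xi_T-\lambda1_A\|\le C|\lambda|a\sqrt r. \tag{C2}$$

Define

$$e(\sigma)=\int dx\Big[\frac{(\partial_\tau\xi)^2}{8\eta}+\chi\nabla\xi\cdot V\nabla\xi\Big],\qquad\mathcal E=\int_r^\infty e(\sigma)\,d\sigma.$$

Fourier transformation shows that the two terms in $e$ are equal, and that $\langle\xi_T,\partial_\tau\xi_T\rangle=8\eta\,\mathcal E$. The divergence theorem then gives

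$$e(\sigma)=2\chi\lambda^2\iint_{\partial A\times\partial A}\mathbf n\cdot V\mathbf n'\;P_{2\sigma}(x-x')\,dS\,dS',$$

with the kernel periodized.

By scaling, $\sigma e(\sigma)/(\lambda^2a^2)$ depends only on $\sigma/\ell$. It is bounded and decays exponentially for large $\sigma/\ell$. As $\sigma/\ell\to0$, the inner integral concentrates on the tangent plane. The integral of $P_{2\sigma}$ over that plane is the value at zero of a Cauchy density, namely $1/[2\pi\sigma\omega(\mathbf n)]$. The ratio therefore tends to $\kappa/2$. For fixed $\lambda$,

$$\mathcal E=\big(\tfrac12\kappa\lambda^2+o(1)\big)a^2\ln\ell, \tag{C3}$$

and $\mathcal E\le C\lambda^2a^2\ln\ell$ for all $\lambda$.

We need two general facts. First, put $\varphi=\Phi'(b)-\rho$. Taking $c=-2\varphi$ in Eq. (4) and using $\tilde\Phi\ge0$ gives the first inequality below. The second then follows from Eq. (4):

$$\|\varphi\|^2\le\tilde\Phi(b),\qquad\Big|\sqrt{\tilde\Phi(b+c)}-\sqrt{\tilde\Phi(b)}\Big|\le\tfrac12\|c\|. \tag{C4}$$

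Second, write $u=b-\bar b$ and $f=\rho+\varphi$. The integrand of $\mathcal U(b,f)$ equals

$$-\overline{u\varphi}-2\eta\bar\varphi^2+\iint dk\,dk'\,f(k)[1-f(k')]\big(e^{u'-u}-1-u'+u\big), \tag{C5}$$

where $u=u(k)$ and $u'=u(k')$.

### 3. Upper bound

Choose the path

$$b_\tau=\xi_\tau-\lambda|\Omega|(1-\tau/T)+v\cdot\nabla\xi_\tau.$$

The second term removes the spatial mean at $\tau=0$. Here $u=v\cdot\nabla\xi$, and $|u|\le1$ when $r_0$ is large. The double integral in Eq. (C5) is thus

$$\chi\nabla\xi\cdot V\nabla\xi+O\big(|\nabla\xi|^3+|\nabla\xi|^2\,\overline{|\varphi|}\big).$$

Put $y(\tau)=\tilde\Phi_\tau(b_\tau)$. Lemma 2 gives $\dot y=\langle\varphi,\mathcal Db\rangle+\mathcal U(b,f)$. The term $\langle\varphi,v\cdot\nabla\xi\rangle$ cancels the first term of Eq. (C5). For the terms containing $\bar\varphi$, use

$$\bar\varphi\,\partial_\tau\bar b-2\eta\bar\varphi^2\le\frac{(\partial_\tau\bar b)^2}{8\eta}.$$

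The remaining transport term is $\langle\varphi,\mathcal D(v\cdot\nabla\xi)\rangle$. Equations (C2) and (C4) therefore yield

$$\dot y\le e(\sigma)+\frac{\lambda^2\ell^d}{8\eta T^2}+\frac{C|\lambda|^3a^2}{\sigma^2}+\frac{C(|\lambda|+\lambda^2)a}{\sigma^{3/2}}\sqrt y.$$

An inequality $\dot y\le g_1+g_2\sqrt y$ with $g_1,g_2\ge0$ implies

$$\sqrt{y(T)}\le\Big[y(0)+\int g_1\Big]^{1/2}+\frac12\int g_2.$$

At fixed $\ell$, the quantity $y(0)\le\frac14\|b_0\|^2$ is $\lambda^2o(1)$ as $T\to\infty$, uniformly in $\lambda$. The same is true of $\lambda^2\ell^d/(8\eta T)$. Choose $T(\ell)$ so that both are at most $\lambda^2$. Finally, replace $b_T$ by $\lambda1_A$ using Eqs. (C2) and (C4). This gives

$$\sqrt{\tilde\Phi_T(\lambda1_A)}\le\sqrt{\mathcal E}+C|\lambda|\sqrt{1+|\lambda|}\;a. \tag{C6}$$

### 4. Lower bound

Fix $\lambda$ and choose

$$f^*=\rho+\varphi^*,\qquad\varphi^*=\frac{\partial_\tau\xi}{4\eta}+2\chi\,v\cdot\nabla\xi.$$

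Equation (C1) says that $\overline{\mathcal D\varphi^*}=0$. For large $r_0$ we have $\|\varphi^*\|_\infty\le\delta:=C|\lambda|/\sigma\le\chi/2$. Hence $0\le f^*\le1$ and $f^*(k)[1-f^*(k')]\ge\chi-\delta$.

Apply Lemma 3 with this $f^*$ and $b_T=\xi_T$, and integrate by parts. Since $\langle\varphi^*_T,\xi_T\rangle=2\mathcal E$,

$$\tilde\Phi_T(\xi_T)=\tilde\Phi_0(b_0)-\langle\varphi^*_0,b_0\rangle+2\mathcal E+\int_0^T\big[\mathcal U(b,f^*)-\langle b,\mathcal D\varphi^*\rangle\big]d\tau. \tag{C7}$$

The path $b$ is unknown, so we bound the last integrand for every $b$. The exponential bracket in Eq. (C5) is nonnegative. After symmetrization in $k$ and $k'$, it is $\cosh(u'-u)-1\ge(u'-u)^2/2$. The double integral is therefore at least $(\chi-\delta)\overline{u^2}$.

Because $\overline{\mathcal D\varphi^*}=0$, we may replace $b$ by $u$ in $\langle b,\mathcal D\varphi^*\rangle$. Completing the square in $u$ gives

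$$\begin{aligned}\mathcal U(b,f^*)-\langle b,\mathcal D\varphi^*\rangle&\ge-\frac{\|2\chi\,v\cdot\nabla\xi+\mathcal D\varphi^*\|^2}{4(\chi-\delta)}-\frac{\|\partial_\tau\xi\|^2}{8\eta}\\&\ge-e(\sigma)-\frac{C(\lambda^2+|\lambda|^3)a^2}{\sigma^2}.\end{aligned}$$

The last step uses Eq. (C2).

For the boundary terms, $\tilde\Phi_0(b_0)\ge0$ and $\|b_0\|_\infty\le|\lambda|+4T$. At fixed $\ell$, the function $\varphi^*_0/\lambda$ decays exponentially in $T$, uniformly in $\lambda\neq0$. Enlarging $T(\ell)$ therefore ensures $|\langle\varphi_0^*,b_0\rangle|\le|\lambda|(1+|\lambda|)$. Equation (C7) now gives

$$\tilde\Phi_T(\xi_T)\ge\mathcal E-C_\lambda a^2,$$

where $C_\lambda$ is independent of $\ell$.

By Eqs. (C2) and (C4), replacing $\xi_T$ by $\lambda1_A$ changes $\sqrt{\tilde\Phi_T}$ by at most $C_\lambda a$. Together with Eqs. (C3) and (C6), this proves Proposition 2 and Theorem 3. ∎

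## References

[1] Q. Yang, Y. Zuo and D. E. Liu, *Keldysh nonlinear sigma model for a free-fermion gas under continuous measurements*, arXiv:2207.03376.

[2] X. Cao, A. Tilloy and A. De Luca, *Entanglement in a fermion chain under continuous monitoring*, arXiv:1804.04638.

[3] I. Poboiko, P. Pöpperl, I. V. Gornyi and A. D. Mirlin, *Theory of free fermions under random projective measurements*, arXiv:2304.03138.

[4] M. Fava, L. Piroli, T. Swann, D. Bernard and A. Nahum, *Nonlinear sigma models for monitored dynamics of free fermions*, arXiv:2302.12820.

[5] I. Poboiko, I. V. Gornyi and A. D. Mirlin, Phys. Rev. Lett. **132**, 110403 (2024); K. Chahine and M. Buchhold, arXiv:2309.12391.

[6] M. Fava, L. Piroli, D. Bernard and A. Nahum, *Monitored fermions with conserved U(1) charge*, arXiv:2407.08045.

[7] C. Niederegger, T. Vovk, E. Starchl and L. M. Sieberer, *Absence of measurement- and unraveling-induced entanglement transitions in continuously monitored one-dimensional free fermions*, arXiv:2510.19459.

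[8] *Quantum dynamics of monitored free fermions: Evolution of quantum correlations and scaling at measurement-induced phase transition*, arXiv:2512.01772.

[9] T. Ishiyama, K. Fujimoto and T. Sasamoto, *Exact current fluctuations in a tight-binding chain with dephasing noise*, arXiv:2504.06989.

[10] F. Golse, P.-L. Lions, B. Perthame and R. Sentis, J. Funct. Anal. **76**, 110 (1988).

[11] J.-C. Mourrat, *Hamilton–Jacobi equations for mean-field disordered systems*, Ann. Henri Lebesgue **4**, 453 (2021).

[12] S. Gopalakrishnan, E. McCulloch and R. Vasseur, *Monitored fluctuating hydrodynamics*, arXiv:2504.02734.

[13] J. Costa, P. Ribeiro and A. De Luca, *Macroscopic fluctuation theory of stochastic systems undergoing monitoring*, arXiv:2610.18500.

[14] G. Eilenberger, Z. Phys. **214**, 195 (1968).

[15] L. C. Evans, *Partial Differential Equations*, 2nd ed. (AMS, 2010), Chaps. 3 and 10.

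[16] L. Fidkowski, J. Haah and M. B. Hastings, Quantum **5**, 382 (2021).

[17] Z. Xiao, T. Ohtsuki and K. Kawabata, *Universal stochastic equations of monitored quantum dynamics*, arXiv:2408.16974.

[18] I. Klich and L. Levitov, Phys. Rev. Lett. **102**, 100502 (2009).

[19] M. Boué and P. Dupuis, Ann. Probab. **26**, 1641 (1998).
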